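\documentclass[11pt]{article}
\usepackage[top=2cm,bottom=2cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\lto}{\rightsquigarrow}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Stationary states and horseshoes of controlled differential equations beyond the stable regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
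\maketitle

\begin{abstract}
We study the inside of the random attractor of a dissipative Young equation driven by fractional Brownian motion, with no smallness imposed on the noise. Under a controllability condition, and provided that no Lyapunov exponent vanishes, the equation has a stationary state, i.e.\ a stationary solution that is a function of the driving path alone. If some exponent is positive, there is a continuum of such states, and they approximate the statistical equilibrium. In that case the time-$T$ map also contains a conjugate copy of every subshift whose entropy is less than $T$ times the sum of the positive exponents. These results follow from a version of Katok's closing and horseshoe theorems, which we prove for smooth random dynamical systems over an arbitrary aperiodic ergodic noise.
\end{abstract}

\section{Introduction}
We are interested in the long-time dynamics of the equation
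\begin{equation}\label{eq}
dy_t=[Ay_t+f(y_t)]\,dt+g(y_t)\,dx_t,\qquad y_t\in\R^d,
\end{equation}
where $A$ is a stable matrix, the integral is that of Young, and $x$ is a realization $\omega$ of a process with stationary increments, such as fractional Brownian motion. The solutions form a random dynamical system $\varphi$ over the shift $\theta$ of the noise \cite{arnold}. The counterpart of an equilibrium is a \emph{stationary state}, that is, a random variable $a$ with
\begin{equation}\label{state}
\varphi(t,\omega)a(\omega)=a(\theta_t\omega),\qquad t\in\R,
\end{equation}
for all $\omega$ in an invariant set of full measure.

Duc and Hong \cite{DH} ask whether such states exist and what the attractor of \eqref{eq} looks like. They show that it consists of one stationary state when $g$ is linear or bounded and the Lipschitz constants of $f$ and $g$ are small. They also point out how poorly its structure is understood in general. The probabilistic approach of \cite{hairer,HO} needs no smallness, but it yields a stationary \emph{law}. The corresponding solution lives on an enlarged probability space and need not be a function of the noise. It is such a function when the system synchronizes; see \cite{lejan,FGS} for independent increments, and \cite{BG1,BG2} for recent work on negative exponents and synchronization under fractional noise.

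In these works a stationary state arises as the limit of solutions that attract each other, and this mechanism is lost once a Lyapunov exponent is positive. The stable manifold theory of \cite{MS} covers saddles, but it takes the stationary state as given. Nor does topology supply one. A dissipative ordinary differential equation has an equilibrium by Brouwer's theorem, but Ochs and Oseledets \cite{OO} showed that the random analogue of that theorem is false.

For a single diffeomorphism, the unstable regime is described by Katok \cite{katok}: a measure without zero exponents is approximated by periodic orbits, and its entropy is approximated by horseshoes. His argument closes an orbit that returns near its starting point and then repeats it, which is impossible when the noise never repeats. The random substitutes known to us are of three kinds. Random periodic points and horseshoes exist under uniform hyperbolicity \cite{gundlach,HLL}. Horseshoes along random return times exist for classes of nonuniformly expanding maps \cite{LTT}. Positive entropy gives weak horseshoes \cite{HL,HZ}, in which visits to two sets can be prescribed along a set of times of positive density; these provide neither a conjugacy nor a stationary state.

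In this paper we prove Katok's theorems for random flows, and use them to construct stationary states of \eqref{eq} without any stability. Theorem \ref{general} holds for every aperiodic ergodic noise, after passing to a finite cover of the noise space. For fractional noise we show that the cover is trivial and bound the entropy from below, which gives Theorem \ref{main}. To our knowledge the conclusions are new for Brownian noise too. As in Katok's theorem, zero exponents are excluded, and we leave that case open.

The method replaces closing by joining. We fix finitely many boxes and record the hyperbolic passages between them. A passage depends only on the noise during its own time interval, and passages can be concatenated. The noise itself selects a sparse sequence of times and one box at each of them, and we join consecutive boxes by passages. The only obstruction is a splitting of the sample measures into finitely many classes that do not communicate. For fractional noise, the class of a point is determined by its position and the future of the noise. This is incompatible with the ability of the past to squeeze the sample measure into a small ball, unless there is just one class.

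Section 2 contains the assumptions, the main result and the solution estimates. Passages are introduced in Subsection 3.1, and the general theorem is proved in Subsection 3.2. Subsection 3.3 treats fractional noise. It ends with an example in which noise turns a globally stable equilibrium into a horseshoe. Three auxiliary lemmas are deferred to the Appendix.

\section{Preliminaries and main results}
Let $H\in(0,1)$ and fix $\alpha\in(0,H)$, with $\alpha>\frac12$ if $H>\frac12$. Let $\Omega$ be the space of paths $\omega:\R\to\R^m$ with $\omega_0=0$ that are locally limits of smooth paths in the $\alpha$-H\"older seminorm $\|\cdot\|_\alpha$. Let $\bP$ be the law of two-sided fractional Brownian motion with index $H$ and independent components. The shift $\theta_t\omega=\omega_{t+\cdot}-\omega_t$ is ergodic \cite{GS} and aperiodic, i.e.\ almost no orbit is periodic. We write $\cF_s^t$ for the $\sigma$-algebra of the increments on $[s,t]$, and $\cF=\cF_{-\infty}^\infty$. The solution of \eqref{eq} from $y$ is $\varphi(t,x)y$.

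\medskip
\noindent{\bf Assumptions}

\smallskip
$(\mathbf H_1)$ $\|e^{At}\|\le C_Ae^{-\lambda_At}$ for $t\ge0$, with $\lambda_A>0$. The maps $f,g$ are smooth, their derivatives of every positive order are bounded, $g$ is bounded, and $\limsup_{|y|\to\infty}|f(y)|/|y|<\lambda_A/C_A$.

\smallskip
$(\mathbf H_2)$ Either $H>\frac12$, or $g$ is constant.

\smallskip
$(\mathbf H_3)$ There is a point $y_*$ with two properties. First, for every compact $K\subset\R^d$ and $\delta>0$ there are $T>0$ and a smooth path $k$ with $\varphi(T,k)K\subset B(y_*,\delta)$. Second, the derivative of $x\mapsto\varphi(1,x)y_*$ is onto at some smooth path $k^0$.

\medskip
The sizes of $Df$, $g$ and $Dg$ are unrestricted. By Proposition \ref{control}, $(\mathbf H_3)$ holds if the drift has a globally stable equilibrium at which the noise is nondegenerate. It also holds if $f$ is bounded and $g$ is a constant matrix of rank $d$.

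Under $(\mathbf H_1)$ and $(\mathbf H_2)$, $\varphi$ is a cocycle of smooth diffeomorphisms, and $\varphi(t,x)y$ is continuously differentiable in $(x,y)$ \cite[Chapter 11]{FV}. For $z=(\omega,y)$ put
\[
y_t=\varphi(t,\omega)y,\qquad z_t=\Theta_tz=(\theta_t\omega,y_t),\qquad J_t(z)=D\varphi(t,\omega)(y).
\]
An \emph{invariant measure} is a $\Theta$-invariant probability $\mu=\mu_\omega(dy)\bP(d\omega)$. It is \emph{adapted} if $\mu_\omega$ can be chosen $\cF_{-\infty}^0$-measurable. Adapted invariant measures are the statistical equilibria, and they are the stationary solutions whose uniqueness is studied in \cite{hairer,HO}. We identify a stationary state $a$ with the ergodic measure $\delta_{a(\omega)}\bP(d\omega)$.

The integrability condition that we need is
\begin{equation}\label{int}
\int\sup_{0\le t\le1}\log M(z_t)\,d\mu<\infty,
\end{equation}
where
\[
M(z)=1+\sup_{0\le t\le1,\ |y'-y|\le1}\Big(\|J_t(z)^{-1}\|+\|D\varphi(t,\omega)(y')\|+\|D^2\varphi(t,\omega)(y')\|\Big).
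\]
An ergodic $\mu$ satisfying \eqref{int} has Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$. It is \emph{hyperbolic} if none of them is zero. The number of positive exponents is its \emph{index}, and their sum is denoted by $\lambda^+$.

For a partition $\cP$ of $\Omega\times\R^d$, let $\cP_j^n$ be the partition that records the cells of $z_j,z_{j+1},\dots,z_n$. The \emph{fibre entropy} \cite{bogen} is the supremum $h_\mu$ of $h(\cP)=\lim\frac1nH_\mu(\cP_0^n|\cF)$ over partitions of finite entropy. We say that stationary states $a_k$ \emph{converge to} $\mu$ if $\E\psi(\omega,a_k(\omega))\to\int\psi\,d\mu$ for all bounded measurable $\psi$ that are continuous in $y$. A \emph{subshift} is a closed subset of some $\{1,\dots,N\}^\Z$ that is invariant under the shift $\sigma$.

Our conclusions for equation \eqref{eq} are collected in the next theorem.

\begin{theorem}\label{main}
Assume $(\mathbf H_1)$--$(\mathbf H_3)$. Then \eqref{eq} has a pullback attractor $\cA$ and an ergodic adapted invariant measure. Let $\mu$ be such a measure and suppose that it is hyperbolic; for $d=2$ it suffices that $\lambda_1\ne0$.
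\begin{enumerate}
\item[(i)] There are hyperbolic stationary states $a_k$, of the same index as $\mu$, that converge to $\mu$. Almost surely $\operatorname{supp}\mu_\omega\subset\overline{\{a_k(\omega):k\ge1\}}\subset\cA(\omega)$.
\item[(ii)] If $\lambda_1>0$, there is a continuum of hyperbolic stationary states of this index, any two of which differ almost surely. No such state is adapted.
\item[(iii)] Let $T>0$ and let $X$ be a subshift with $h_{\rm top}(X)<T\lambda^+$. There is a measurable family of topological embeddings $\pi_\omega:X\to\cA(\omega)$ such that almost surely
\begin{equation}\label{conj}
\varphi(T,\omega)\circ\pi_\omega=\pi_{\theta_T\omega}\circ\sigma .
\end{equation}
In particular, the time-$T$ map contains the full shift on $N$ symbols whenever $N<e^{T\lambda^+}$.
\end{enumerate}
\end{theorem}

\subsection{Solution estimates and controllability}
The first statement follows the arguments of \cite[Proposition 4.6]{HO} and \cite[Theorem 3.11]{DH}.

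\begin{proposition}\label{apriori}
Under $(\mathbf H_1)$ and $(\mathbf H_2)$ there are a pullback attractor $\cA$ and an ergodic adapted invariant measure. Every invariant measure satisfies \eqref{int}.
\end{proposition}
\begin{proof}
Let $\Xi$ denote a polynomial in $\|x\|_{\alpha,[0,r]}$, which may change from line to line. Suppose that $H>\frac12$ and put $p=1/\alpha<2$. By \cite[Corollary 2.5]{DH}, the $p$-variation of $y$ on $[0,r]$ is at most $(1+|y_0|)\Xi$. As $g$ is bounded, the $2$-variation of $g(y)$ is at most $(1+|y_0|)^{p/2}\Xi$. Young's estimate gives
\[
\sup_{t\le r}\Big|\int_0^te^{A(t-s)}g(y_s)\,dx_s\Big|\le(1+|y_0|)^{p/2}\Xi .
\]
For constant $g$ and any $H$, integration by parts bounds the left side by $\Xi$. Variation of constants, the growth condition on $f$ and Gronwall's lemma now give $|y_r|\le\frac12|y_0|+\Xi$ for a large fixed $r$.

Iterating, we obtain a pullback absorbing ball whose radius is $\cF_{-\infty}^0$-measurable, tempered and has all moments. Hence there is an $\cF_{-\infty}^0$-measurable attractor, which carries every invariant measure \cite{crauel}. The derivatives in $M$ solve linear equations whose drivers have norms polynomial in $|y|$ and $\|\omega\|_{\alpha,[0,2]}$. So the integrand in \eqref{int} is bounded by a polynomial in these two quantities, and is integrable.

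By the Krylov--Bogolyubov argument, the adapted invariant measures form a nonempty compact convex set \cite{crauel}. The shifts of $\cF_{-\infty}^0\otimes\mathcal B(\R^d)$ form a generating filtration, so invariant sets belong to this $\sigma$-algebra up to null sets. Conditioning on an invariant set therefore preserves adaptedness, and extreme points are ergodic.
\end{proof}

\begin{proposition}\label{control}
Assume $(\mathbf H_1)$ and $(\mathbf H_2)$. Then $(\mathbf H_3)$ holds in each of the following cases.
\begin{enumerate}
\item[(a)] The equation $\dot y=Ay+f(y)$ has a globally asymptotically stable equilibrium $y_*$, and the pair $(A+Df(y_*),g(y_*))$ satisfies Kalman's rank condition.
\item[(b)] $f$ is bounded and $g$ is a constant matrix of rank $d$.
\end{enumerate}
\end{proposition}
\begin{proof}
The derivative in $(\mathbf H_3)$ is $k\mapsto\int_0^1J_1J_s^{-1}g(y_s)\,dk_s$, which in both cases is onto at $k^0=0$. In case (a) the first property holds with $k=0$.

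In case (b), the convolution of $f$ with a wide Gaussian has an arbitrarily small Lipschitz constant. Approximate this Gaussian weakly by the occupation measure of a smooth $1$-periodic loop $\gamma$ with $\gamma(0)=0$. Since $Df$ is bounded and Lipschitz, we can arrange that $\bar f(v)=\int_0^1[A\gamma(s)+f(v+\gamma(s))]\,ds$ has Lipschitz constant less than $\lambda_A/C_A$. Then $\dot v=Av+\bar f(v)$ has a globally exponentially stable equilibrium $y_*$. Take $gk_t=\gamma(Nt)$ with $N$ an integer. By averaging, $v=y-gk$ converges as $N\to\infty$ to the solution of this equation, uniformly on compact sets of times and initial points. At integer times $v=y$.
\end{proof}

\section{The structure of random attractors}
In Subsections 3.1 and 3.2, $(\Omega,\cF,\bP)$ is any standard Borel probability space with a measurable, ergodic and aperiodic flow $\theta$. The system $\varphi$ is any measurable cocycle of $C^2$ diffeomorphisms of $\R^d$ which, with its first two derivatives, is continuous in $(t,y)$. We fix an ergodic hyperbolic invariant measure $\mu$ satisfying \eqref{int}.

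Replacing $\mu_\omega$ by the value that $\varphi(t,\omega)^{-1}\mu_{\theta_t\omega}$ takes for almost every $t$, we may assume that $\varphi(t,\omega)\mu_\omega=\mu_{\theta_t\omega}$ for all $t$, on an invariant set of full measure. Measurability is understood in the universal sense. This covers the analytic sets below, as well as our choices, which are made by von Neumann's selection theorem.

\subsection{Hyperbolic random dynamical systems}
Fix $0<\chi<\min_i|\lambda_i|$. Let $\Pi(z)$ be the projection onto the stable Oseledets space $E^s(z)$ along the unstable space $E^u(z)$. By the multiplicative ergodic theorem \cite[Theorem 3.4.11 and Section 4.3]{arnold}, there are an invariant Borel set $Z$ of full measure and a finite Borel function $l\ge M$ on $Z$ such that, for $t\ge0$,
\begin{equation}\label{pesin}
\|J_t(z)\Pi(z)\|+\|J_{-t}(z)(I-\Pi(z))\|\le l(z)e^{-\chi t},\qquad l(z_{\pm t})\le e^{\chi t/4}l(z).
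\end{equation}
Choose $l_0$ so that $\Lambda=\{z\in Z:l(z)\le l_0,\ |y|\le l_0\}$ has measure greater than $\frac12$. After shrinking $Z$, every forward orbit in $Z$ visits $\Lambda$ with asymptotic frequency $\mu(\Lambda)$.

A \emph{box} is a pair $R=(c,\Pi)$ consisting of a point and a projection of rank $\dim E^s$. It defines coordinates $y^-=\Pi(y-c)$ and $y^+=(I-\Pi)(y-c)$. Let $D_R^-$ and $D_R^+$ be the closed balls of radius $\rho$ about $0$ in the ranges of $\Pi$ and $I-\Pi$. The radius $\rho$ is fixed in Lemma \ref{crucial}. Products carry the maximum norm.

Given $\omega$ and $s<t$, a \emph{passage from $(R,s)$ to $(R',t)$} is a family of orbits, indexed by $(\eta,\zeta)\in D_R^-\times D_{R'}^+$, such that
\begin{equation}\label{passage}
(y_s^-,y_t^+)=(\eta,\zeta),\qquad(\eta,\zeta)\mapsto(y_s^+,y_t^-)\ \text{ is $\tfrac12$-Lipschitz and bounded by }\rho/2 .
\end{equation}
The coordinates are those of $R$ at time $s$ and of $R'$ at time $t$. This is the classical cross form of a hyperbolic map, see e.g.\ \cite{PY}. Whether a passage exists depends only on the two boxes and the map $\varphi(t-s,\theta_s\omega)$.

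\begin{lemma}\label{concat}
(i) Given passages from $(R,s)$ to $(R',t)$ and from $(R',t)$ to $(R'',t')$, the orbits that belong to both form a passage from $(R,s)$ to $(R'',t')$.

(ii) Given passages from $(R_j,t_j)$ to $(R_{j+1},t_{j+1})$ for all $j\in\Z$, exactly one orbit belongs to all of them. Changing the passages with $|j|>N$ moves its position at time $t_0$ by $O(2^{-N})$.
\end{lemma}
\begin{proof}
The $j$-th passage prescribes $(y_{t_j}^+,y_{t_{j+1}}^-)$ as a function of $(y_{t_j}^-,y_{t_{j+1}}^+)$. The coordinates at the junctions thus solve a fixed point problem for a $\frac12$-contraction of a product of discs, in which each junction interacts only with its neighbours. This proves (ii). In (i) the fixed point is a $\frac12$-Lipschitz function of the outer data $(y_s^-,y_{t'}^+)$, and \eqref{passage} follows.
\end{proof}

The next lemma produces the passages. It is the only place where we need to solve the nonlinear dynamics.

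\begin{lemma}\label{crucial}
There are $\rho,\delta,L>0$ with the following property. Say that a box $(c,\Pi)$ \emph{fits} $z=(\omega,y)\in\Lambda$ if $|c-y|+\|\Pi-\Pi(z)\|\le2\delta$. Let $z_s,z_t\in\Lambda$ with $t-s\ge L$, and let $R,R'$ fit $z_s,z_t$ respectively. Then there is a passage from $(R,s)$ to $(R',t)$ whose orbits $\tilde y$ satisfy
\begin{equation}\label{shadow}
|\tilde y_r-y_r|\le\tfrac12e^{-\chi\min(r-s,\,t-r)/2},\qquad s\le r\le t.
\end{equation}
\end{lemma}
\begin{proof}
Constants $C$ depend only on $l_0$ and $\chi$.

{\bf Step 1.} Divide $[s,t]$ by points $s=r_0<\dots<r_N=t$ with steps in $[\frac12,1]$. Put $d_k=\min(r_k-s,t-r_k)$ and $l_k=l(z_{r_k})$. Since both ends lie in $\Lambda$, we have $l_k\le l_0e^{\chi d_k/4}$. The differences $w_k=\tilde y_{r_k}-y_{r_k}$ satisfy
\[
w_{k+1}=J_{r_{k+1}-r_k}(z_{r_k})w_k+Q_k(w_k),\qquad Q_k(0)=0,\qquad\|DQ_k(w)\|\le l_k|w|\quad(|w|\le1).
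\]
Let $G_{kj}=J_{r_k-r_j}(z_{r_j})\Pi(z_{r_j})$ for $j\le k$ and $G_{kj}=-J_{r_k-r_j}(z_{r_j})(I-\Pi(z_{r_j}))$ for $j>k$. Then $\|G_{kj}\|\le l_je^{-\chi|r_k-r_j|}$. For $u\in E^s(z_s)$ and $v\in E^u(z_t)$ of norm at most $2\rho$, every solution of
\begin{equation}\label{LP}
w_k=J_{r_k-s}(z_s)u+J_{r_k-t}(z_t)v+\sum_{j=1}^NG_{kj}Q_{j-1}(w_{j-1}),\qquad0\le k\le N,
\end{equation}
solves the recursion.

Use the norm $\|w\|_*=\max_ke^{3\chi d_k/4}|w_k|$. The first two terms of \eqref{LP} have norm at most $C\max(|u|,|v|)$. Moreover
\[
l_jl_{j-1}e^{-3\chi d_{j-1}/4}\le C,\qquad\sum_je^{-\chi|r_k-r_j|}e^{-3\chi d_j/4}\le Ce^{-3\chi d_k/4}.
\]
So the sum in \eqref{LP} is $Cb$-Lipschitz on the ball $\|w\|_*\le b\le1$. For small $\rho$, the contraction principle gives a solution that vanishes at $(u,v)=0$ and is $C$-Lipschitz in $(u,v)$. Between $r_k$ and $r_{k+1}$ the distance of the two orbits is at most $l_k|w_k|\le C\rho e^{-\chi d_k/2}$. This gives \eqref{shadow} for small $\rho$. By \eqref{LP}, the map $(u,v)\mapsto(w_0-u,w_N-v)$ is $C(\rho+e^{-\chi L})$-Lipschitz.

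{\bf Step 2.} Let $\Pi,\Pi'$ be the projections of $R,R'$. Since the boxes fit, $|(I-\Pi)u|\le2\delta|u|$ and $|\Pi'v|\le2\delta|v|$. Hence
\[
(\tilde y_s^-,\tilde y_t^+)=(\Pi u,(I-\Pi')v)+e_1(u,v),\qquad(\tilde y_s^+,\tilde y_t^-)=e_2(u,v),
\]
where $|e_i(0)|\le C\delta$ and $\operatorname{Lip}e_i\le C(\rho+\delta+e^{-\chi L})$. The linear term is a nearly isometric isomorphism. Take $\rho$ small, $L$ large and then $\delta/\rho$ small. By the Lipschitz inverse function theorem, the first map has a $2$-Lipschitz inverse on $D_R^-\times D_{R'}^+$. Composing $e_2$ with this inverse gives \eqref{passage}.
\end{proof}

The pairs $(y,\Pi(z))$ with $z\in\Lambda$ form a bounded set. We fix a $\delta$-net in it, consisting of $q$ boxes, and let $R(z)$ be the first of these boxes within distance $\delta$ of $(y,\Pi(z))$.

For $z,z'\in Z$ over the same $\omega$, write $z\lto z'$ if there are arbitrarily large $s<t$ such that $z_s,z'_t\in\Lambda$ and a passage leads from $(R(z_s),s)$ to $(R(z'_t),t)$. This relation is invariant under the flow. It is reflexive by Lemma \ref{crucial}. It is also transitive: a passage that arrives at the box of $z'$ can be continued along $z'$ to the start of a later passage, by Lemmas \ref{concat} and \ref{crucial}. Finally, by Lemma \ref{crucial},
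\begin{equation}\label{meet}
\text{if }R(z_s)=R(z'_s)\text{ for arbitrarily large }s,\text{ then }z\lto z'\text{ and }z'\lto z .
\end{equation}
Put $F(z)=\{y':z\lto(\omega,y')\}$.

\begin{lemma}\label{classes}
There is an integer $n\ge1$ such that, for almost every $\omega$, the space $\R^d$ splits into $n$ sets of $\mu_\omega$-measure $1/n$, called \emph{classes}, with the following property. For $\mu_\omega$-almost every $y$, the set $F(\omega,y)$ is the class of $y$ up to a null set. If the two-point measure $\mu^{(2)}=\mu_\omega(dy)\mu_\omega(dy')\bP(d\omega)$ is ergodic, then $n=1$.
\end{lemma}
\begin{proof}
The function $\mu_\omega(F(z))$ is invariant, so it equals a constant $c$ almost everywhere. The pairs in $\Lambda$ with the same box have $\mu^{(2)}$-measure at least $\mu(\Lambda)^2/q$. Poincar\'e recurrence and \eqref{meet} give $c>0$, and $c=1$ if $\mu^{(2)}$ is ergodic.

If $y'\in F(z)$, then $F(\omega,y')\subset F(z)$, and for typical points these sets have equal measure. Hence two typical sets $F(z)$ over the same $\omega$ are either equal or disjoint, up to null sets, and almost every point $y'$ of such a set has that set as its $F(\omega,y')$. The set of $z'$ with $\mu_\omega\{y:(\omega,y)\lto z'\}>0$ is invariant and has positive measure, so it has full measure. Thus the sets $F(z)$ cover almost every point, and there are $n=1/c$ of them.
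\end{proof}

\subsection{Existence of stationary states and horseshoes}
We can now prove the random version of Katok's theorems.

\begin{theorem}\label{general}
Let $\mu$ be an ergodic hyperbolic invariant measure satisfying \eqref{int}, and let $n$ be as in Lemma \ref{classes}. After replacing $(\Omega,\bP,\theta)$ by an ergodic $n$-to-one extension, which is $\Omega$ itself if $n=1$, and $\mu$ by an isomorphic lift, the following hold.
\begin{enumerate}
\item[(i)] There are stationary states $a_k$ that converge to $\mu$. Almost surely $\operatorname{supp}\mu_\omega\subset\overline{\{a_k(\omega):k\ge1\}}$.
\item[(ii)] If $h_\mu>0$, there is a continuum of stationary states, any two of which differ almost surely.
\item[(iii)] For every $T>0$ and every subshift $X$ with $h_{\rm top}(X)<Th_\mu$, there is a measurable family of topological embeddings $\pi_\omega:X\to\R^d$ satisfying \eqref{conj}.
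\end{enumerate}
All these orbits visit a fixed bounded set at times tending to $-\infty$. Each of these stationary states that satisfies \eqref{int} is hyperbolic and has the index of $\mu$.
\end{theorem}
\begin{proof}
{\bf Step 1.} We first reduce to one class. Consider the map $z\mapsto(\omega,n\mu_\omega|_{F(z)})$. It takes $\Theta$ to the flow $(\omega,\nu)\mapsto(\theta_t\omega,\varphi(t,\omega)\nu)$, where $\nu$ ranges over probability measures on $\R^d$. With the image of $\mu$, this flow is an ergodic, aperiodic, $n$-to-one extension of $\theta$. Over it, $\mu$ has sample measures $\nu$. The exponents are unchanged, and so is the fibre entropy, since the conditional entropies change by at most $\log n$. We may therefore assume that $z\lto z'$ for $\mu^{(2)}$-almost every pair.

{\bf Step 2.} Next we construct passages between boxes selected by the noise. Fix $\eps>0$ and finitely many test functions $\psi$, bounded by $1$ and $1$-Lipschitz in $y$. If $h_\mu>0$, fix also $0<h<h_\mu$.

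The set $G_0=\{\omega:\mu_\omega\{y:(\omega,y)\in\Lambda\}>\frac12\}$ has positive probability. For $\omega\in G_0$, let $R_\omega$ be the first of the $q$ boxes such that
\begin{equation}\label{hub}
\mu_\omega\{y:(\omega,y)\in\Lambda,\ R(\omega,y)=R_\omega\}\ge\frac1{2q}.
\end{equation}
For almost every $z$ over $G_0$, some point $z'$ from the set in \eqref{hub} satisfies $z'\lto z$. Following $z'$ first and then the connecting passage, we find a time $s(z)>0$ with $z_{s(z)}\in\Lambda$ and a passage
\begin{equation}\label{entry}
\text{from }(R_\omega,0)\text{ to }(R(z_{s(z)}),s(z)).
\end{equation}
Define the tube
\begin{equation}\label{tube}
B_t(z)=\{y':|y'_r-y_r|\le e^{-\chi\min(r,\,t-r)/2}\text{ for }0\le r\le t\}.
\end{equation}
Given $S>0$ and $T_0\ge S+L$, let $Y$ be the set of $z$ over $G_0$ such that $s(z)\le S$ and, for all $t\ge T_0$ and all the test functions,
\begin{equation}\label{good}
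\Big|\frac1t\int_0^t\psi(z_r)\,dr-\int\psi\,d\mu\Big|\le\eps,\qquad\mu_{\theta_S\omega}(B_{t-S}(z_S))\le\frac{e^{-ht}}{8q}.
\end{equation}
The second condition is omitted if $h_\mu=0$. Take $S$ large and then $T_0$ large. By Birkhoff's theorem and Lemma \ref{tubelemma}, there is a Borel set $G\subset G_0$ of positive probability on which the section $Y_\omega$ has $\mu_\omega$-measure greater than $1-\frac1{4q}$. We remain free to increase $T_0$.

Let $\omega\in G$ and $\theta_t\omega\in G$ with $t\ge T_0$. By \eqref{hub} at $\theta_t\omega$, the set
\[
W=\{y\in Y_\omega:z_t\in\Lambda,\ R(z_t)=R_{\theta_t\omega}\}
\]
has $\mu_\omega$-measure at least $\frac1{4q}$. For $y\in W$, concatenate \eqref{entry} with the passage of Lemma \ref{crucial} along $z$ on $[s(z),t]$. This gives a passage from $(R_\omega,0)$ to $(R_{\theta_t\omega},t)$.

If the passages of $y$ and $y'$ share an orbit, then $y'_S\in B_{t-S}(z_S)$ by \eqref{shadow}. So by \eqref{good} we can choose successively $N(t)=\lceil e^{ht}\rceil$ points of $W$ whose passages are pairwise disjoint. If $h_\mu=0$ we choose one point and put $N(t)=1$. We make these choices measurably in $(\omega,t)$ and number the passages $1,\dots,N(t)$.

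{\bf Step 3.} By Lemma \ref{markers} there is a set $\Sigma\subset G$ whose visiting times $\{t_j\}=\{t:\theta_t\omega\in\Sigma\}$ have positive density and gaps at least $T_0$. A \emph{code} is a function $\kappa$ on this set of times with $\kappa(t_j)\in\{1,\dots,N(t_{j+1}-t_j)\}$. On each interval $[t_j,t_{j+1}]$ it selects one of the passages chosen for the pair $(\theta_{t_j}\omega,t_{j+1}-t_j)$.

Let $\Gamma(\omega,\kappa)$ be the position at time $0$ of the unique orbit given by Lemma \ref{concat}(ii). By that lemma, $\Gamma(\omega,\cdot)$ is continuous in the product topology. It is injective, because distinct passages on an interval are disjoint. Uniqueness gives
\begin{equation}\label{equiv}
\varphi(t,\omega)\Gamma(\omega,\kappa)=\Gamma(\theta_t\omega,\kappa(\cdot+t)),\qquad t\in\R.
\end{equation}
At the times $t_j$ the orbit lies within $2\rho$ of the centre of one of the $q$ boxes.

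{\bf Step 4.} By \eqref{equiv}, the constant code $1$ defines a stationary state $a$. By \eqref{shadow} and \eqref{good}, the mean of $\psi(\theta_r\omega,a(\theta_r\omega))$ over any interval $[t_j,t_{j+1}]$ differs from $\int\psi\,d\mu$ by at most $\eps+(2S+2/\chi)/T_0$. For large $T_0$ the ergodic theorem gives $|\E\psi(\omega,a(\omega))-\int\psi\,d\mu|\le2\eps$.

Convergence to $\mu$ is determined by countably many test functions of this kind \cite{crauel}, so we obtain a sequence $a_k$ converging to $\mu$. Testing with $\psi(\omega,y)=1\wedge\inf_k|y-a_k(\omega)|$ gives the statement about the support. This proves (i).

If $h_\mu>0$, then $N(t)\ge2$. Each set $\Sigma_\gamma$ of Lemma \ref{markers} defines a code $\kappa(t_j)=1+\mathbf 1_{\Sigma_\gamma}(\theta_{t_j}\omega)$, and hence a stationary state. Two such codes differ almost surely, which proves (ii).

For (iii), take $h$ with $h_{\rm top}(X)<Th$. Given $\xi\in X$, let $\kappa_\xi(t_j)$ be the lexicographic rank of the word $(\xi_i:iT\in[t_j,t_{j+1}))$ among the words of $X$ of the same length. This length is at most $1+(t_{j+1}-t_j)/T$, so $\kappa_\xi$ is a code if $T_0$ is large. The map $\pi_\omega(\xi)=\Gamma(\omega,\kappa_\xi)$ is continuous and injective on the compact space $X$. Identity \eqref{conj} is \eqref{equiv} with $t=T$.

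{\bf Step 5.} It remains to check hyperbolicity. Our orbits have parameters $(\eta,\zeta)$ of norm at most $\rho/2$ in each passage. By invariance of domain, all sufficiently close orbits belong to that passage too. So a solution of the variational equation, with coordinates $v_j^\pm$ at time $t_j$, satisfies
\[
\max(|v_j^+|,|v_{j+1}^-|)\le\tfrac12\max(|v_j^-|,|v_{j+1}^+|).
\]
If $|v_j^+|\ge|v_j^-|$, it follows that $|v_{j+1}^+|\ge2|v_j^+|$ and $|v_{j+1}^+|\ge|v_{j+1}^-|$. As the times $t_j$ have positive density, a subspace of dimension $\dim E^u$ grows exponentially in forward time. By symmetry, a subspace of dimension $\dim E^s$ grows exponentially in backward time. Under \eqref{int} there are therefore $\dim E^u$ positive and $\dim E^s$ negative exponents.
\end{proof}

\begin{remark}
Theorem \ref{general} uses no independence and no nondegeneracy of the noise. Subject to its hypotheses, it applies to the general driving processes of \cite{DH}, to Stratonovich flows and to rough equations. Aperiodicity is essential. Under periodic forcing, Katok's orbits generally have a longer period than the forcing and are not stationary states. An aperiodic noise supplies arbitrarily sparse marker times, much as in Krieger's embedding theorem \cite{krieger}. When all exponents are negative, the $n$ classes correspond to the atoms of Le Jan \cite{lejan}.
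\end{remark}

\subsection{Fractional noise}
We return to equation \eqref{eq} under $(\mathbf H_1)$--$(\mathbf H_3)$. Let $\mu$ be an ergodic adapted invariant measure, with $\mu_\omega$ chosen $\cF_{-\infty}^0$-measurable. Our aim is to show that $n=1$ and $h_\mu\ge\lambda^+$ when $\mu$ is hyperbolic.

A path $k$ with $\dot k\in C_c^\infty$ lies in the Cameron--Martin space of $\bP$, because $\int|\tau|^{2H-1}|\widehat{\dot k}(\tau)|^2d\tau<\infty$. Translation by $k$ therefore preserves $\bP$-null sets. Paths with $\dot k\in C_c^\infty(s,t)$ are dense among the increments on $[s,t]$ of paths in $\Omega$.

By $(\mathbf H_3)$ we can thus choose $k^1,\dots,k^d\in\Omega$ with $\dot k^i\in C_c^\infty(0,1)$ such that the map
\begin{equation}\label{Psi}
\xi\mapsto\varphi(1,x+\xi\cdot k)y,\qquad\xi\cdot k=\textstyle\sum_i\xi_ik^i,
\end{equation}
has an invertible derivative at $\xi=0$ when $(x,y)=(k^0,y_*)$. By continuity there are a neighbourhood $\cU$ of $(k^0|_{[0,1]},y_*)$ and $r_*>0$ with the following properties, uniformly for $(x,y)\in\cU$ and $|\xi|\le r_*$. The map \eqref{Psi} is injective in $\xi$ with Jacobian bounded away from zero, it takes values in a fixed ball $B_*$, and it is $C_*$-Lipschitz in $y$. Adding $\xi\cdot k$ to $\omega$ changes neither $\mu_\omega$ nor the increments after time $1$.

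\begin{lemma}\label{squeeze}
For $\beta>0$ let $G_\beta=\{\omega:\mu_\omega(B(y_*,\beta))\ge0.9,\ \|\omega-k^0\|_{\alpha,[0,1]}<\beta\}$. Then $\bP(G_\beta|\cF_1^\infty)>0$ almost surely.
\end{lemma}
\begin{proof}
Let $E\in\cF_1^\infty$ have positive probability. Choose a closed ball $K$ with $\bP(\mu_\omega(K)\ge0.9)>1-\bP(E)$, and take $T$ from $(\mathbf H_3)$ for $K$ and $\beta$. The event $E'=E\cap\{\mu_{\theta_{-T}\omega}(K)\ge0.9\}$ has positive probability and depends only on the increments outside $(-T,1)$.

Let $O$ be the event that $\varphi(T,\theta_{-T}\omega)K\subset B(y_*,\beta)$ and $\|\omega-k^0\|_{\alpha,[0,1]}<\beta$. It is a nonempty open condition on the increments on $[-T,1]$. So countably many translates of $O$, by paths with derivative in $C_c^\infty(-T,1)$, cover $\Omega$. These translations preserve $E'$ and null sets. Hence $\bP(E'\cap O)>0$, and $E'\cap O\subset E\cap G_\beta$ up to a null set.
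\end{proof}

\begin{lemma}\label{density}
Under $\mu$, the conditional law of $y$ given $\cF_0^\infty$ has a density $p(\omega,y)$. Moreover $\lambda_1+\dots+\lambda_d\le0$.
\end{lemma}
\begin{proof}
Let $N\in\cF_0^\infty\otimes\mathcal B(\R^d)$ have Lebesgue null sections. We must show that $\mu(N)=0$. The set $U=\{z:(\omega|_{[0,1]},y)\in\cU\}$ has positive measure by Lemma \ref{squeeze}.

Fix $t\ge1$ and put $N_t=U\cap\Theta_{-t}N$. For each $(\omega,y)$, the set of $\xi$ with $(\omega+\xi\cdot k,y)\in N_t$ is Lebesgue null. Indeed, at these $\xi$ the map $\xi\mapsto\varphi(t,\omega+\xi\cdot k)y$ is a local diffeomorphism, and its value lies in a null set that does not depend on $\xi$. The translations by $\xi\cdot k$ preserve $\mu$-null sets, so Fubini's theorem gives $\mu(N_t)=0$. Thus $\mu(N\cap\Theta_tU)=0$ for every $t\ge1$. By ergodicity, almost every $z$ lies in $\Theta_tU$ for a set of $t\ge1$ of positive measure. Hence $\mu(N)=0$.

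Given $\cF_0^\infty$, the point $y_t$ has a density whose value at $y_t$ is $p(z)/|\det J_t(z)|$. The probability that this value is less than $\eps$ and $|y_t|\le r$ is at most $\eps\Leb B(0,r)$. Since the law of $y_t$ does not depend on $t$, the family $|\det J_t|$, $t\ge0$, is bounded in probability. This gives the last claim.
\end{proof}

\begin{theorem}\label{oneclass}
If $\mu$ is hyperbolic, then $n=1$.
\end{theorem}
\begin{proof}
{\bf Step 1.} We show that the class of a point is determined by its position and the future of the noise. Fix a future $\omega^+=\omega|_{[0,\infty)}$, and let $Z(\omega^+)$ consist of all points of $Z$ with this future and an arbitrary past. Passages at positive times depend only on $\omega^+$. So the definition of $\lto$ makes sense on $Z(\omega^+)$, where it is again reflexive and transitive and satisfies \eqref{meet}. Call $z$ and $z'$ equivalent if $z\lto z'\lto z$.

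There are fewer than $2q$ equivalence classes. Indeed, take any $2q$ points. As each visits $\Lambda$ with frequency greater than $\frac12$, more than $q$ of them are in $\Lambda$ at arbitrarily large times. So some pair shares a box at arbitrarily large times, and \eqref{meet} applies.

Now let $z,\tilde z\in Z(\omega^+)$ have the same position $y$. They have the same forward orbit, the same $J_t$ for $t\ge0$ and hence the same stable space. The operator $\Delta=\Pi(z)-\Pi(\tilde z)$ vanishes on this space and takes values in it, so $\Delta=\Pi(z)\Delta(I-\Pi(z))$. By \eqref{pesin},
\[
\|\Pi(z_t)-\Pi(\tilde z_t)\|=\|J_t\Delta J_t^{-1}\|\le l(z)\,l(z_t)\,e^{-2\chi t}\|\Delta\|\to0 .
\]
Both $z_t$ and $\tilde z_t$ lie in $\Lambda$ for arbitrarily large $t$, and for large such $t$ the box $R(\tilde z_t)$ fits $z_t$. Lemma \ref{crucial} gives $z\lto\tilde z$, and by symmetry the two points are equivalent.

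The equivalence classes therefore project to finitely many disjoint analytic subsets of $\R^d$. Adding the complement of their union, we get a finite partition $\{E_i(\omega^+)\}$ of $\R^d$. If $(\omega,y),(\omega,y')\in Z$ and $y,y'$ lie in the same cell, then $y'\in F(\omega,y)$. By Lemma \ref{classes},
\begin{equation}\label{small}
\mu_\omega(E_i(\omega^+))\le1/n\quad\text{for all }i\text{ and almost every }\omega .
\end{equation}

{\bf Step 2.} We now use the past to put most of the mass in one cell. Let $\Omega_1$ be a Borel set of full measure of paths $\omega$ such that $\mu_{\theta_1\omega}=\varphi(1,\omega)\mu_\omega$ and \eqref{small} holds at $\theta_1\omega$. The set $\Omega_2$ of paths $\omega$ with $\omega+\xi\cdot k\in\Omega_1$ for almost every $\xi$ also has full measure. By Lemma \ref{squeeze} there is a future $\omega^+$ such that, for every $\beta>0$, some $\omega\in\Omega_2\cap G_\beta$ has $(\theta_1\omega)^+=\omega^+$. Fix it, and write $E_i=E_i(\omega^+)$.

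Let $\xi$ be uniformly distributed in $B(0,r_*)$. For $(x,y)\in\cU$, the point \eqref{Psi} has a density on $B_*$ that is bounded uniformly in $(x,y)$. By inner regularity there are compact sets $K_i\subset E_i$ such that this point lies in $\bigcup_iK_i$ with probability at least $0.9$, for all $(x,y)\in\cU$.

Choose $\beta$ so small that $\cU$ contains the $\beta$-neighbourhood of $(k^0,y_*)$ and $2C_*\beta$ is less than the distance between any two of the $K_i$. Take $\omega\in\Omega_2\cap G_\beta$ as above. The average over $\xi$ of
\[
\mu_\omega\Big\{y\in B(y_*,\beta):\varphi(1,\omega+\xi\cdot k)y\in\bigcup_iK_i\Big\}
\]
is at least $0.81$. So this measure exceeds $\frac12$ for some $\xi$ with $\tilde\omega=\omega+\xi\cdot k\in\Omega_1$. The image of $B(y_*,\beta)$ has diameter at most $2C_*\beta$ and meets only one $K_i$. Hence $\mu_{\theta_1\tilde\omega}(E_i)>\frac12$ for this $i$. Since $(\theta_1\tilde\omega)^+=\omega^+$, inequality \eqref{small} forces $n=1$.
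\end{proof}

The next bound is one half of the entropy formula, which for independent random maps is due to Ledrappier and Young \cite{LY}. We adapt the proof of Ma\~n\'e \cite{mane}.

\begin{proposition}\label{entropy}
If $\mu$ is hyperbolic, then $h_\mu\ge\lambda^+$.
\end{proposition}
\begin{proof}
We may assume that $\lambda^+>0$. Fix $0<\eps<\lambda^+$ and take $r(z)$ and $D_N(z)$ from Lemma \ref{volume}. Let
\[
E=\{z:r(z)\ge b,\ |y|\le1/b,\ p(z)\le1/b\},
\]
with $b>0$ so small that $\mu(E)>1-\eps$. For $z\in E$ let $\tau(z)$ be the first return time to $E$ under $\Theta_1$, and put $\varrho(z)=b\prod_{0\le j<\tau(z)}(eM(z_j))^{-1}$. By Kac's formula and \eqref{int}, $\log\varrho$ is integrable on $E$.

Let $\cQ$ be the partition that has $E^c$ as one cell, and on $E$ records the largest dyadic cube of diameter at most $\varrho(z)$ containing $y$. The generation of this cube is integrable and $|y|\le1/b$, so $\cQ$ has finite entropy.

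Let $z\in E$, and let $z'$ have the same future noise and the same cell of $\cQ_0^N$. Then $y'\in D_N(z)$. Indeed, if $z_i\in E$ with $i\le N$ and $0\le j<\tau(z_i)$, the two orbits are at time $i+j$ within distance $be^{-j}\le r(z_{i+j})$. Also $z'\in E$, so $p(z')\le1/b$. Therefore
\[
\mu\big(\cQ_0^N(z)\,\big|\,\cF_0^\infty\big)\le b^{-1}\Leb D_N(z)\le b^{-1}C(z)e^{-(\lambda^+-\eps)N},\qquad z\in E .
\]
By Fatou's lemma, $\liminf\frac1NH_\mu(\cQ_0^N|\cF_0^\infty)\ge(1-\eps)(\lambda^+-\eps)$. On the other hand, the chain rule and invariance give
\[
H_\mu(\cQ_0^N|\cF_0^\infty)=\sum_{j=0}^NH_\mu\big(\cQ\,\big|\,\cQ_{-j}^{-1}\vee\cF_{-j}^\infty\big).
\]
The terms decrease to $H_\mu(\cQ|\cQ_{-\infty}^{-1}\vee\cF)=h(\cQ)\le h_\mu$. Now let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{apriori} gives the attractor, the measure $\mu$, and condition \eqref{int} for all invariant measures. If $d=2$ and $\lambda_1\ne0$, then $\lambda_2<0$ by Lemma \ref{density}, so $\mu$ is hyperbolic.

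By Theorem \ref{oneclass} and Proposition \ref{entropy}, Theorem \ref{general} applies over $\Omega$ itself, with $h_\mu\ge\lambda^+$. Its orbits visit a fixed bounded set at times tending to $-\infty$, so they lie in the pullback attractor. Finally, a stationary state has zero fibre entropy. If it is hyperbolic with a positive exponent, Proposition \ref{entropy}, applied to its own measure, shows that it cannot be adapted.
\end{proof}

\begin{remark}
Consider the inverted pendulum of \cite[Example 3.13]{DH}, with $\sigma_2=\sigma_3=0$, $\sigma_4\ne0$ and independent noises of a common index $H>\frac12$. There the stationary state is obtained for a small vertical excitation $\sigma_1$. Proposition \ref{control}(a) applies and $d=2$. So a stationary state exists for every $\sigma_1$ at which $\lambda_1\ne0$.
\end{remark}

We close by showing that the unstable case occurs for every $H>\frac12$, even when the unperturbed equation is globally exponentially stable.

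\begin{example}[Horseshoes created by noise]
Let $\phi,\varsigma\in C_b^\infty(\R)$ be nonnegative, with $\{\varsigma>0\}=(-\infty,1)$ and $\{\phi>0\}=(2,\infty)$. For $K\ge1$ and $y=(v,w)\in\R\times\R^2$ consider
\[
dv=-v\,dt+dx^1,\qquad dw=\big[-w+K\phi(v)e^{-|w|^2}w^\perp\big]dt+\varsigma(v)\,dx',\qquad x'=(x^2,x^3).
\]
Without noise $|y_t|=e^{-t}|y_0|$, and Proposition \ref{control}(a) applies with $y_*=0$. The linearization is triangular. For an ergodic adapted $\mu$, one exponent is $-1$, and the two exponents of the $w$-block have sum $-2$. We claim that $\lambda_1>0$ for large $K$. Then $\mu$ is hyperbolic, and all parts of Theorem \ref{main} apply.

The component $v$ is the stationary fractional Ornstein--Uhlenbeck process driven by $x^1$. Let $\dots<s_j<t_j<s_{j+1}<\dots$ be its alternating entrance times into $\{v<1\}$ and $\{v>2\}$, with $s_0\le0<s_1$. Since the H\"older norm of $v$ has all moments, these cycles occur with a finite frequency $\nu>0$.

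On $[s_j,t_j]$ the flow is $w\mapsto e^{s_j-t_j}w+\eta_j$, where $\eta_j=\int_{s_j}^{t_j}e^{r-t_j}\varsigma(v_r)\,dx'_r$. On $[t_j,s_{j+1}]$, of length $\ell_j$, it multiplies $w$ by $e^{-\ell_j}$ and rotates it by the angle $K\Phi_j(|w|)$, where
\[
\Phi_j(r)=\int_0^{\ell_j}\phi(v_{t_j+s})\exp(-e^{-2s}r^2)\,ds,\qquad0<-r\Phi_j'(r)\le C\ell_j\quad(r>0).
\]
Up to a rotation and the factor $e^{s_j-s_{j+1}}$, the derivative over one cycle is the shear
\[
S_je=e+K\Phi_j'(|w|)\langle e,w\rangle\,w^\perp/|w|,\qquad w=w_{t_j}.
\]

Start a fixed tangent vector at time $0$, and let $e_j$ be its direction at time $s_j$. Condition on $x^1$, on $y_0$ and on $x'$ up to time $s_j$. Then $e_j$ is known, and $w_{t_j}$ is Gaussian with covariance $b_j^2I$. Here $b_j>0$ depends only on $x^1$, and not on $K$. Moreover $|w_{t_j}|\le\sum_{i\le j}e^{t_i-t_j}|\eta_i|$, which is finite and does not depend on $K$. These bounds and $\Phi_j$ are stationary marks of the cycles.

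Call the $j$-th cycle good if
\[
|\langle e_j,w_{t_j}\rangle|\ge\eps,\qquad|w_{t_j}|\le1/\eps,\qquad\min_{[\eps,1/\eps]}|\Phi_j'|\ge\eps .
\]
By the ergodic theorem there is an $\eps>0$, independent of $K$, for which the expected proportion of cycles that are not good is asymptotically less than $\frac14$. A good cycle has $|S_je_j|\ge K\eps^2-1$, and every cycle has $\log|S_je_j|\ge-\log\|S_j^{-1}\|\ge-\log K-C\ell_j$. By Fatou's lemma, with positive probability at least three quarters of the first $N$ cycles are good for infinitely many $N$. Hence, for large $K$,
\[
\lambda_1\ge\nu\Big(\frac34\log(K\eps^2-1)-\frac14\log K\Big)-C-1>0 .
\]
\end{example}

\section*{Appendix}
The setting here is that of Subsection 3.1.

\begin{lemma}[Markers]\label{markers}
Let $\bP(G)>0$ and $T_0>0$. There is a measurable $\Sigma\subset G$ such that, on an invariant set of full measure, $\{t:\theta_t\omega\in\Sigma\}$ has gaps at least $T_0$ and positive density in both time directions. There are also subsets $\Sigma_\gamma\subset\Sigma$, $\gamma\in[0,1]$, such that for $\gamma\ne\gamma'$ almost every orbit meets $\Sigma_\gamma\triangle\Sigma_{\gamma'}$.
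\end{lemma}
\begin{proof}
By Rudolph's theorem \cite{rudolph}, an aperiodic ergodic flow is a special flow under a roof taking any two prescribed rationally independent values. Take both larger than $T_0$. The base is ergodic and has no atoms. By Fubini's theorem, the slice of $G$ at some height has positive base measure. Let $\Sigma$ be this slice, and let $\Sigma_\gamma$ be a subset of relative base measure $\gamma$. The claims follow from the ergodic theorem for the base.
\end{proof}

\begin{lemma}[Mass of tubes]\label{tubelemma}
The tubes \eqref{tube} satisfy $\underline h(z):=\liminf_{t\to\infty}-\frac1t\log\mu_\omega(B_t(z))\ge h_\mu$ for almost every $z$.
\end{lemma}
\begin{proof}
For $s\ge0$ we have $\varphi(s,\omega)B_{t+s}(z)\subset B_t(z_s)$. So $\underline h$ does not increase along orbits, and it is constant almost everywhere.

Let $\cP$ be a partition of $\R^d$ by finitely many coordinate hyperplanes, whose $r$-neighbourhoods have mass $O(r)$ under the law of $y$. Almost every hyperplane has this property. Together with $\cF$, a refining sequence of such partitions generates, so the supremum of $h(\cP)$ over them is $h_\mu$.

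By the Borel--Cantelli lemma, $y_j$ is at distance at least $j^{-2}$ from the hyperplanes for all large $j$. Put $N=\lfloor t-\sqrt t\rfloor$ and $N'=\lceil\sqrt N\rceil$. For large $t$ the tube $B_t(z)$ is then contained in the cell $\cP_{N'}^N(z)$. This cell consists of at most $|\cP|^{N'}$ cells of $\cP_0^N$. Hence the inequality
\[
\mu_\omega(\cP_{N'}^N(z))\le N^2|\cP|^{N'}\mu_\omega(\cP_0^N(z))
\]
fails on a set of measure at most $N^{-2}$, and almost surely it holds for all large $N$. By the relative Shannon--McMillan--Breiman theorem \cite{bogen}, $-\frac1N\log\mu_\omega(\cP_0^N(z))$ converges almost everywhere to a function with mean $h(\cP)$. Therefore $\underline h\ge h(\cP)$.
\end{proof}

\begin{lemma}[Volume of dynamical balls]\label{volume}
For $\eps>0$ there are measurable functions $0<r(z)\le1$ and $C(z)<\infty$, with $r(z_1)\ge r(z)/e$, such that the sets $D_N(z)=\{y':|y'_j-y_j|\le r(z_j),\ j=0,\dots,N\}$ satisfy
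\[
\Leb D_N(z)\le C(z)e^{-(\lambda^+-\eps)N}.
\]
\end{lemma}
\begin{proof}
Use Lyapunov inner products \cite[Section 4.3]{arnold}. They are equivalent to the Euclidean one up to a slowly varying factor, and they make $E^s$ and $E^u$ orthogonal. They can be chosen so that $J_1$ contracts $E^s$ by $e^{-\chi}$, expands $E^u$ by $e^\chi$, and has determinant at least $e^{\lambda^+-\eps/2}$ in absolute value on $E^u$.

By \eqref{int} there is a slowly varying $r$ such that, in these norms, $B(y,r(z))$ has radius at most $1$ and $D\varphi(1,\omega)$ is $\eps'$-close to $J_1(z)$ on this ball. Take $\eps'$ small, and consider a slice of $D_N(z)$ parallel to $E^u(z)$. Up to time $N$, differences of its points and vectors tangent to it remain in the cone $\{|w^s|\le|w^u|\}$. So the $E^u$-coordinate at time $N$ is an injective function on the slice. It takes values in the unit ball, and its Jacobian gains a factor of at least $e^{\lambda^+-\eps}$ at each step. The change of variables formula and Fubini's theorem finish the proof.
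\end{proof}

\end{document}
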